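# Fluctuations of the Minkowski content of SLE: a central limit theorem and a transition at κ = 4(√7 − 1)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lawler and Rezaei proved that $\varepsilon^{d-2}$ times the area of the $\varepsilon$-neighbourhood of an $\mathrm{SLE}_\kappa$ arc converges to its natural length, where $\kappa<8$ and $d=1+\kappa/8$. We show that the exact exponent of the error is $\min(d/2,\,6/\kappa)$. For $\kappa<4(\sqrt7-1)$ we prove that the error, divided by $\varepsilon^{d/2}$, converges to a nondegenerate independent Brownian motion run at natural time. For $\kappa>4(\sqrt7-1)$, double points destroy this limit theorem.

## 1. Introduction

Let $\gamma$ be chordal $\mathrm{SLE}_\kappa$ in $\mathbb H$ from $0$ to $\infty$, parametrized by capacity. Assume $0<\kappa<8$ and put $d=1+\kappa/8$. Write $K^\varepsilon$ for the closed $\varepsilon$-neighbourhood of $K$.

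**Previous results.** Lawler and Rezaei [LR, Theorem 1.1] proved that almost surely, for all $s<t$,
$$\varepsilon^{d-2}\operatorname{Area}(\gamma[s,t]^\varepsilon)\to\Theta_t-\Theta_s. \tag{1}$$
Here $\Theta$ is continuous and strictly increasing, and it is the natural parametrization of [LS, LZ]. In interior squares their proof bounds the $L^2$ error by an unspecified positive power of $\varepsilon$ [LR, Theorem 3.2].

Later work describes the limit in detail. It gives finiteness of all moments [RZ], sharp exponential integrability [Z3], the optimal regularity of the curve in natural time [Z1, HY], and an identification with an exact Hausdorff measure [O, Z2]. To my knowledge, neither the order nor the law of the error in (1) was known for any $\kappa\in(0,8)$.

**New results.** Let $0\le s<t\le\infty$, and let $f:\mathbb C\to\mathbb R$ be continuous, with compact support if $t=\infty$. Put
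$$A^\varepsilon_{s,t}(f)=\varepsilon^{d-2}\int_{\gamma[s,t]^\varepsilon}f\,dA,\qquad \mu_{s,t}(f)=\int_s^t f(\gamma(u))\,d\Theta_u,\qquad X^\varepsilon_{s,t}=A^\varepsilon_{s,t}-\mu_{s,t}.$$
Thus $X^\varepsilon_{s,t}(1)$ is the error in (1). Let $G$ be the SLE Green's function and let $\kappa_c=4(\sqrt7-1)\approx6.583$. Note that $d/2<6/\kappa$ exactly when $\kappa<\kappa_c$.

**Theorem 1.** Let $\kappa<\kappa_c$. There is a constant $\sigma=\sigma(\kappa)\in(0,\infty)$ such that, as $\varepsilon\to0$,
$$\varepsilon^{-d/2}X^\varepsilon_{s,t}(f)\ \Longrightarrow\ \sigma\int_s^t f(\gamma(u))\,dB_{\Theta_u},$$
where $B$ is a Brownian motion independent of $\gamma$. The convergence in law holds jointly with $\gamma$ and for any finite family of triples $(s,t,f)$. Moreover, for $f\in C_c(\mathbb H)$,
$$\varepsilon^{-d}\,\mathbb E\big[X^\varepsilon_{0,\infty}(f)^2\big]\to\sigma^2\int f^2G\,dA.$$

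**Theorem 2.** Let $\kappa_c\le\kappa<8$ and $\eta>0$.

(a) $X^\varepsilon_{s,t}(f)=o(\varepsilon^{6/\kappa-\eta})$ in probability. This also holds in $L^2$ if $(s,t)=(0,\infty)$ and $f\in C_c(\mathbb H)$.

(b) Almost surely there are rationals $0<s<t$ such that, for all small $\varepsilon$,
$$\max\big(|X^\varepsilon_{0,s}(1)|,\ |X^\varepsilon_{s,t}(1)|,\ |X^\varepsilon_{0,t}(1)|\big)\ge\varepsilon^{6/\kappa+\eta}.$$

Consequently, for every $\kappa<8$, the supremum of those $\nu$ for which the error in (1) is $o(\varepsilon^\nu)$ in probability for all $s<t$ equals $\min(d/2,6/\kappa)$. Theorem 1 covers $\kappa=2,\,8/3,\,3,\,4,\,16/3,\,6$, and its conclusion is false for $\kappa>\kappa_c$. I do not identify a limit law for $\kappa\ge\kappa_c$.

**Method.** We write the error as an Itô integral plus a small remainder (§§3, 4, 6). We bound its bracket by a two-point supermartingale (§5), prove that the bracket converges (§7), and show that the limit is nonzero (§8).

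The use of the reverse flow follows [RS, LS], and the product ansatz in §5 is modelled on [SW]. The monotonicity of parallel sets in §4 goes back to Kneser and Stachó; see [RW]. A similar competition between Gaussian noise and self-intersections occurs for the range of stable walks [LGR].

## 2. Notation and quoted results

Put $a=2/\kappa>1/4$, so that $d=1+1/(4a)$. The Loewner equation is $\partial_tg_t=a/(g_t-W_t)$, where $W$ is a standard Brownian motion with filtration $(\mathcal F_t)$. Let $F_t=g_t^{-1}(\cdot+W_t)$ and $D_t=F_t(\mathbb H)$. The Markov property reads $F_{t+u}=F_t\circ\tilde F_u$ and $\gamma[t,\infty)=F_t(\tilde\gamma)$, where tildes denote a copy independent of $\mathcal F_t$.

We freely use continuity and transience of $\gamma$, continuity of $F_t$ on $\overline{\mathbb H}$, the Koebe and Beurling estimates, and the bound $|F_t(w)-w|\lesssim\sqrt t+\sup_{u\le t}|W_u|$; see [RS, L].

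For $w\in\mathbb H$ write $y=\operatorname{Im}w$ and $S=y/|w|$. Let $Q(w)$ be the open hyperbolic disc of radius $1$ about $w$. With $\hat c$ as in (A) below,
$$G(w)=\hat c\,(2y)^{d-2}S^{4a-1},\qquad \dot G(w):=-\partial_xG(w)=(4a-1)G(w)\operatorname{Re}(1/w).$$
Since $4a+1/(4a)\ge2$, we have $G(w)\lesssim|w|^{d-2}$.

For a conformal map $F:\mathbb H\to D$ with inverse $g$, and $z=F(w)$, put
$$r_F(w)=y|F'(w)|,\qquad G_F(z)=|F'(w)|^{d-2}G(w),\qquad \dot G_F(z)=|F'(w)|^{d-2}\dot G(w).$$
Both $G_F$ and $\dot G_F$ are zero off $D$. By Koebe's theorem, $\delta_z:=\operatorname{dist}(z,D^c)$ lies between $r_F(w)/2$ and $2r_F(w)$. We abbreviate $r_t=r_{F_t}$.

Besides (1), we quote three results.

**(A)** [LR, Proposition 4.1 and Theorem 4.2]. Let $\mathbb P_\theta$ be the law of SLE in $\mathbb D$ from $e^{2i\theta}$ to $1$. Uniformly in $\theta$, as $\lambda\to0$,
$$\mathbb P_\theta(\operatorname{dist}(0,\gamma)\le\lambda)=\hat c\,\lambda^{2-d}\sin^{4a-1}\theta\,(1+o(1)).$$
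After integration against $\sin\theta\,d\theta$, the relative error is $O(\lambda)$.

**(B)** [AK]. For real $x\ne0$, $\mathbb P(\operatorname{dist}(x,\gamma)\le\lambda)\lesssim(\lambda/|x|)^{4a-1}$. Hence $\mathbb P(\operatorname{dist}(w,\gamma)\le Ly)\lesssim(LS)^p$ for $L\ge1$ and $0<p\le4a-1$.

**(C)** [MW, Theorem 1.1]. For $4<\kappa<8$, the double points of $\gamma$ almost surely have Hausdorff dimension $2-(12-\kappa)(4+\kappa)/(8\kappa)=d-6/\kappa$.

By localization it suffices to treat $f\in C_c(\mathbb C)$. Also, (1) implies $A^\varepsilon_{s,t}(f)\to\mu_{s,t}(f)$ almost surely. Indeed, for a partition $(t_k)$ of a finite interval $[s,t]$, the measure $\sum_kA^\varepsilon_{t_k,t_{k+1}}-A^\varepsilon_{s,t}$ is positive with mass tending to $0$, and $f$ is nearly constant on short arcs. Transience handles $t=\infty$.

## 3. A radial coupling

Let $m_w:\mathbb D\to\mathbb H$ be the Möbius map with $m_w(0)=w$ and $m_w(1)=\infty$. Fix $w$ and put $Z_t=g_t(w)-W_t$. The *radial time* is $u=\log(y/r_t(Z_t))$, so that
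$$du=2a(\operatorname{Im}Z_t)^2|Z_t|^{-4}dt. \tag{2}$$
Put $\theta_u=\arg Z_t$ and $\varphi_u=m_w^{-1}\circ F_t\circ m_{Z_t}$. Then $\varphi_u(0)=0$ and $|\varphi_u'(0)|=e^{-u}$. A direct computation shows that $\varphi_u^{-1}$ is the flow of
$$\partial_u\log\zeta=\frac{e^{2i\theta_u}+\zeta}{e^{2i\theta_u}-\zeta}+i\cot\theta_u. \tag{3}$$
This is a radial Loewner flow followed by a rotation through $\int_0^u\cot\theta$.

Weighting by the martingale $e^{(2-d)u}\sin^{4a-1}\theta_u$, set to zero after the radial lifetime, gives the two-sided radial law $\mathbb P^*$ [LR, §4.2]. Under $\mathbb P^*$,
$$d\theta=\cot\theta\,du+(2a)^{-1/2}dB,$$
and the invariant density is proportional to $\sin^{4a}\theta$.

For $\Phi$ univalent on $\mathbb D$, define
$$\Pi(\theta,\Phi,t)=\sin^{1-4a}\theta\ \mathbb P_\theta\big(\operatorname{dist}(\Phi(0),\Phi(\gamma\cap\mathbb D))\le t\big),\qquad\lambda=t/|\Phi'(0)|.$$
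For $\lambda<e^{-u}/4$, the Markov property gives
$$\Pi(\theta,\Phi,t)=e^{(d-2)u}\,\mathbb E^*_\theta\,\Pi(\theta_u,\Phi\circ\varphi_u,t). \tag{4}$$

**Lemma 3.** Fix $0<\alpha<1$. For small $\lambda$, and with $\delta=|\theta-\tilde\theta|$,
$$|\Pi(\theta,\Phi,t)-\hat c\lambda^{2-d}|\le C\lambda^{2-d+\alpha}, \tag{5}$$
$$|\Pi(\tilde\theta,\Phi,t)-\Pi(\theta,\Phi,t)|\le C\delta\lambda^{2-d+\alpha}+\Pi(\theta,\Phi,t_+)-\Pi(\theta,\Phi,t_-), \tag{6}$$
where $t_\pm=t(1\pm C\delta\lambda)$.

*Proof.* Drive two copies of the $\mathbb P^*$-diffusion by the same Brownian motion. Give $\tilde\theta_u$ the extra drift $\delta\operatorname{sgn}(\theta_u-\tilde\theta_u)$ until they meet. Since $\cot$ is decreasing, they meet by time $1$, and $\int_0^1|\cot\theta_u-\cot\tilde\theta_u|\,du\le\delta$. By Girsanov's theorem, $\tilde\theta$ has its correct law under a density $\mathcal D$ with $\mathbb E\mathcal D=1$ and $\mathbb E|\mathcal D-1|\lesssim\delta$.

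Without the extra drift the distance contracts by $e^{-u}$, since $\cot'\le-1$. Use this contraction until time $u-1$ and the extra drift afterwards. It follows that the law of $\theta_u$ is within $Ce^{-u}$ of equilibrium in total variation.

*Proof of (5).* Let $\mathsf e(\lambda)$ be the supremum of the relative error in (5) over all $\theta$, all $\Phi$, and all ratios $t/|\Phi'(0)|\le\lambda$. It is finite for small $\lambda$, by (A) and distortion.

By distortion, the integrand in (4) lies between the two values $\Pi(\theta_u,\mathrm{id},e^u\lambda(1\pm Ce^u\lambda))$. Replace the law of $\theta_u$ by equilibrium and use the second part of (A). For fixed $u$ and small $\lambda$, this gives
$$\mathsf e(\lambda)\le C_0e^{-u}\,\mathsf e(2e^u\lambda)+C_u\lambda,$$
with $C_0$ independent of $u$. Choose $u$ with $C_0e^{-u}(2e^u)^\alpha\le1/2$ and iterate.

*Proof of (6).* In the first coupling, the driving points and rotation angles in (3) differ by $O(\delta)$. The backward radial flow preserves $\{|\zeta|\le1/2\}$ and is Lipschitz there. So Gronwall's inequality gives $|\varphi_1-\tilde\varphi_1|\lesssim\delta$ on that disc. The function
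$$\log\left|\frac{\Phi(\tilde\varphi_1(\zeta))-\Phi(0)}{\Phi(\varphi_1(\zeta))-\Phi(0)}\right|$$
is harmonic, vanishes at $0$, and is $O(\delta)$ on $|\zeta|=1/2$. Hence it is $O(\delta|\zeta|)$.

Only $|\zeta|\lesssim\lambda$ matters, so $\Pi(\theta_1,\Phi\circ\tilde\varphi_1,t)$ lies between the values $\Pi(\theta_1,\Phi\circ\varphi_1,t_\pm)$. Apply (4) with $u=1$. The remaining term, $\mathbb E[(\mathcal D-1)\Pi(\theta_1,\Phi\circ\tilde\varphi_1,t)]$, is $O(\delta\lambda^{2-d+\alpha})$ by (5) and $\mathbb E(\mathcal D-1)=0$. ∎

## 4. The Itô integrand of the area

Let $E\subset\mathbb C$ be closed and nonempty. Almost every $z\notin E$ has a unique nearest point $e\in E$. Write $z=e+\rho n$ with $\rho>0$ and $|n|=1$.

**Lemma 4.** The image of area under $z\mapsto(e,n,\rho)$ is $\nu_t(de,dn)\,t\,dt$, where the measures $\nu_t$ are nonincreasing and right-continuous in $t$. For a disc $B$ of radius $t$, we have $\nu_t(B\times S^1)\lesssim1$ and
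$$\operatorname{Area}\{z\in B:t\le\rho\le t+h\}\lesssim ht\qquad(0\le h\le t). \tag{7}$$

*Proof.* For finite $E$, use polar coordinates in each Voronoi cell. Monotonicity holds because the cells are convex.

In general, take finite sets increasing to a dense subset of $E$. Nearest points converge almost everywhere, so the image measures converge vaguely. A vague limit of measures on $(0,\infty)$ with nonincreasing densities again has such a density. Apply this after testing against nonnegative functions of $(e,n)$, and take right-continuous versions.

Finally, monotonicity gives $\frac12t^2\nu_t(3B\times S^1)\le\operatorname{Area}(4B)$, which yields both bounds. ∎

**Lemma 5.** Let $g:D\to\mathbb H$ be conformal. If $z,e\in D$ and $|e-z|\le\delta_z$, then
$$|g'(e)|\gtrsim\Lambda^2|g'(z)|,\qquad\Lambda=1+\frac{|g(e)-g(z)|}{\operatorname{Im}g(z)}.$$

*Proof.* We first show $|g'(e)|\gtrsim|g'(z)|$. Put $t=|e-z|$. If $\delta_e\ge2t$, this is the distortion theorem. Otherwise let $e'$ be the point of $[e,z]$ at distance $\delta_e/2$ from $e$. Harnack's inequality in $B(e,\delta_e)$ and in $B(z,t)$ gives
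$$\operatorname{Im}g(e)\gtrsim\operatorname{Im}g(e')\gtrsim(\delta_e/t)\operatorname{Im}g(z).$$
The claim follows from Koebe's theorem and $t\le\delta_z$. Applying the claim also to $-1/(g-\operatorname{Re}g(z))$ gives the factor $\Lambda^2$. ∎

Now fix a conformal map $F:\mathbb H\to D$ and take $E=D^c\cup F(\gamma\cap\mathbb H)$. For $z\in D$,
$$\rho_F(z):=\operatorname{dist}(z,E)=\min_\gamma\varrho,\qquad\varrho(w)=\min(|F(w)-z|,\delta_z),$$
where $\varrho=\delta_z$ on $\mathbb R\cup\{\infty\}$. By Lemma 5, $\varrho$ is Lipschitz for the spherical metric.

**Lemma 6.** For almost every $z\in D$, almost surely one of the following holds.

(I) $0<\rho_F(z)<\delta_z$, and the minimum is attained at a unique point $w_*\in\gamma$.

(II) $\gamma\cup\{\infty\}$ misses the spherical closure of $g(B(z,\delta_z))$.

In case (II), if conformal maps $F_k:\mathbb H\to D_k$ converge locally uniformly to $F$, then $\gamma$ misses $F_k^{-1}(B(z,\operatorname{dist}(z,D_k^c)))$ for large $k$.

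*Proof.* By Fubini's theorem, we may assume that $z\notin E$ and that $z$ has unique nearest points in $E$ and in $D^c$. Call the latter $e_0$, and put $B=B(z,\delta_z)$.

By Beurling's estimate, the convex set $B\cap B(e_0,\eta)$ has $g$-image of spherical diameter $O(\sqrt\eta)$. So the closure of $g(B)$ is $g(\overline B\setminus\{e_0\})\cup\{x_0\}$ for a single point $x_0\in\mathbb R\cup\{\infty\}$. The same diameter bound holds uniformly for the maps $F_k^{-1}$ and their discs, and $F_k^{-1}\to g$ uniformly near $\overline B\setminus B(e_0,\eta/2)$. This proves the last assertion.

If (I) fails, uniqueness of the nearest point shows that $\gamma$ misses $g(\overline B\setminus\{e_0\})$. If $x_0\ne0,\infty$, then $\gamma$ misses $x_0$ almost surely by (B), and (II) holds.

Suppose $x_0\in\{0,\infty\}$. By Koebe's estimates, the points of the radius $[z,e_0)$ at distances $2^{-k}$ from $e_0$ form a hyperbolic quasi-geodesic of $D$. By the Morse lemma, their images approach $x_0$ nontangentially. The set $g(B)$ contains hyperbolic discs of a fixed radius about these images, and by (A) each is hit with probability bounded below. By scaling and the zero–one law of Blumenthal (for $x_0=0$) or Lévy (for $x_0=\infty$), $\gamma$ meets $g(B)$ almost surely. So (I) holds. ∎

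Put $V(z)=\langle n,F'(w_*)\rangle$ in case (I) and $V(z)=0$ in case (II). The bracket is the Euclidean scalar product. For $\varphi\in C_c(D)$, define
$$J^t_F(\varphi)=t\,\mathbb E\int\varphi(e+tn)\,\langle n,F'(g(e))\rangle\,1_{e\in D}\ \nu_t(de,dn).$$
By Lemmas 4 and 5, $J_F^t$ is a signed Radon measure carried by $\{\delta_z\ge t\}$. It therefore acts on $C_c(\mathbb C)$. The function $t\mapsto J_F^t(\varphi)$ is right-continuous, and
$$\int_t^{t+h}J_F^v(\varphi)\,dv=\mathbb E\int\varphi\,V\,1\{t<\rho_F\le t+h\}\,dA. \tag{8}$$

Let $\chi$ equal $1$ on $[0,\varepsilon]$, equal $0$ on $[\varepsilon+h,\infty)$, and be linear in between.

**Lemma 7.**

(a) We have
$$\frac{d}{dx}\Big|_{x=0}\mathbb E\int\varphi\,\chi(\rho_{F(\cdot+x)})\,dA=\frac1h\int_\varepsilon^{\varepsilon+h}J_F^v(\varphi)\,dv.$$
Moreover, (8) remains true if $F'(w_*)$ in $V$ is replaced by $F'(w_*)(1-c_zw_*)$, for any bounded deterministic real function $c_z$.

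(b) The Itô integrand of $\int_{\mathbb H}f\,1\{\operatorname{dist}(z,\gamma\cup\mathbb R)\le\varepsilon\}\,dA$ is $J^\varepsilon_{F_s}(f)$.

(c) Fix $F$. For all but countably many $t$, we have $J^{t_k}_{F_k}(\varphi_k)\to J_F^t(\varphi)$ whenever $t_k\to t$, $F_k\to F$ locally uniformly, and $\varphi_k\to\varphi$ uniformly with supports in one compact subset of $D$.

*Proof.* (a) In both cases of Lemma 6, $\min_{\gamma+x}\varrho$ has derivative $-V(z)$ at $x=0$. The difference quotients are bounded, locally uniformly in $z$, since $\varrho$ is Lipschitz. The corners of $\chi$ are negligible by (7). Dominated convergence gives the first statement.

The same argument applies to dilations of $\gamma$, which preserve its law. Hence $\mathbb E[\chi'(\rho_F)\langle n,F'(w_*)w_*\rangle;\ \text{(I)}]=0$ for almost every $z$. This gives the second statement.

(b) Write $\gamma=\gamma[0,\tau]\cup F_\tau(\tilde\gamma)$. Couple different values of $\tau$ by Brownian scaling of $W|_{[0,\tau]}$, keeping $\tilde\gamma$ fixed. The Hausdorff distance from $\gamma$ to $\tilde\gamma$ is $O(\sqrt\tau+\sup_{[0,\tau]}|W|)$, and $F_\tau(w)=w+W_\tau+O(\tau)$ locally in $\mathbb H$. By Lemma 6,
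$$\min_\gamma\varrho=\min_{\tilde\gamma}\varrho-\tilde V(z)W_\tau+o(\sqrt\tau).$$
Since $\tilde\gamma$ is independent of $W_\tau$, dominated convergence gives
$$\tau^{-1}\mathbb E[\chi(\rho_F(z))W_\tau]\to-\mathbb E[\chi'(\rho_F(z))V(z)].$$

The Itô integrand of any $Y\in L^2$ is the limit in $L^2(ds\otimes\mathbb P)$ of $\tau^{-1}\mathbb E[Y(W_{s+\tau}-W_s)\mid\mathcal F_s]$. Take $Y=\chi(\operatorname{dist}(z,\gamma\cup\mathbb R))$. If $z\in D_s$, the limit is the expression above with $F=F_s$. If $z\notin D_s$, then $Y$ is already determined at time $s$ and the limit is $0$.

Integrate against $f\,dA$, use (8), and let $h\to0$. The terminal variables converge in $L^2$, and the integrands converge pointwise by right-continuity.

(c) For all but countably many $t$, we have $\nu_{t-}=\nu_t$ almost surely. Fix such a $t$. We may assume $\varphi\ge0$. For $v$ near $t$, put
$$j_F^\pm(v)=\mathbb E\int\varphi(e+tn)\langle n,F'(g(e))\rangle^\pm1_{e\in D}\,d\nu_v.$$
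These functions are nonincreasing and continuous at $t$. By Lemma 6, the integrands in the area integrals representing $\int_{v_1}^{v_2}j^\pm_{F_k}(v)\,v\,dv$ converge almost everywhere. By Lemma 5 they are bounded, so the integrals converge. Monotonicity then gives $j^\pm_{F_k}(t_k)\to j_F^\pm(t)$. Replacing $\varphi(e+tn)$ by $\varphi_k(e+t_kn)$ costs $o(1)$. ∎

Define the signed measure $\mathcal H_F^\varepsilon=\varepsilon^{d-2}J_F^\varepsilon-\dot G_F\,dA$.

**Proposition 8.** Fix $0<\alpha<1$ and $0<p<\min(1,4a-1)$. Put $\phi(x)=\min(x^d,x^{d-\alpha})$. Uniformly in $F,w,\varepsilon$,
$$|\mathcal H_F^\varepsilon|\big(F(Q(w))\big)\lesssim\varepsilon^d\,\phi(r_F(w)/\varepsilon)\,S^p/|w|.$$

*Proof.* Put $r=r_F(w)$, and take $\varphi\in C_c(F(Q(w)))$ with $|\varphi|\le1$. Let $C_0$ be a large constant.

*Case $r\ge C_0\varepsilon$.* For $t\in[\varepsilon,2\varepsilon]$,
$$\mathbb P(\rho_{F(\cdot+x)}(z)\le t)=\sin^{4a-1}\theta_x\ \Pi(\theta_x,F\circ m_{g(z)},t),\qquad\theta_x=\arg(g(z)-x).$$
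Here $\lambda\asymp\varepsilon/r$, and $|\theta_x-\theta_0|\lesssim\delta:=|x|/|w|$ for small $x$.

By (5), differentiating the sine factor gives $t^{2-d}[\dot G_F+O(\lambda^\alpha G_F/|w|)]$. By (6), the change of $\Pi$ contributes at most
$$C\delta\lambda^{2-d+\alpha}S^{4a-1}+C\,\mathbb P(|\rho_F(z)-t|\le C\delta\lambda t).$$
Apply (7) in squares of side $t$, and then (5). This shows that the last probability has integral $O(\delta\lambda\cdot r^2\lambda^{2-d}S^{4a-1})$ over $F(Q(w))$.

Average over $t\in[\varepsilon,\varepsilon+h]$, divide by $x$, and let $x\to0$ and then $h\to0$. Lemma 7(a) yields $|\mathcal H_F^\varepsilon(\varphi)|\lesssim r^d\lambda^\alpha S^{4a-1}/|w|$.

*Case $r<C_0\varepsilon$.* The $\dot G_F$ term is $O(r^dS^{4a-1}/|w|)$. The $J$ term vanishes unless $r\asymp\varepsilon$, which we now assume. In Lemma 7(a) take $c_z=\operatorname{Re}(1/g(z))$. Then $|1-c_zg(z)|=S(g(z))$, so $|1-c_zw_*|\lesssim\Lambda y/|w|$. By Lemma 5,
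$$|F'(w_*)(1-c_zw_*)|\lesssim\frac{r}{\Lambda|w|}\lesssim\frac{\varepsilon}{|w|}\Big(1+\frac{\operatorname{dist}(w,\gamma)}{y}\Big)^{-1}.$$
The last factor has mean $O(S^p)$, by (B) and $p<1$. Now (7) and (8) give $|J_F^\varepsilon(\varphi)|\lesssim\varepsilon^2S^p/|w|$. ∎

## 5. A two-point estimate

For $0<\xi<1/2$, put
$$q=\frac{\xi(4a+2-\xi)}{4a},\qquad b=\frac{\xi(2a+1-\xi)}{2a}.$$
Both increase with $\xi$. Also $b<\min(q,1)$ and $b+\xi=2q-\xi/(2a)$. Call $(q,p)$ *admissible* if
$$b+\xi>1,\qquad1-b<p<\min(1,4a-1).$$

We have $q=d/2$ at some $\xi_0<1/2$, and there $b+\xi_0=d-\xi_0/(2a)>1$. At $\xi=1-2a$ the formulas give $b=2-4a$ and $q=d-6/\kappa$. So a suitable $p$ exists exactly when $q>d-6/\kappa$. This is the source of the threshold $\kappa_c$.

Put $d\mathfrak m(w)=S^p|w|^{-1}y^{-2}dA(w)$. Given $s,w_1,w_2$, write
$$Z_j=X_j+iY_j=F_s(w_j),\qquad r_j=r_s(w_j),\qquad\mathsf D=|Z_1-Z_2|+r_1+r_2.$$

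**Proposition 9.** Let $(q,p)$ be admissible and $R\ge1$. There is a finite measure $\mathfrak n$ on $\mathbb H^2$ modulo dilations such that, for every $\ell>0$ and every dilation-invariant Borel function $\psi\ge0$,
$$\mathbb E\int_0^\infty\!ds\iint\psi\,(r_1r_2)^q\,1\{\ell\le\mathsf D\le2\ell,\ |Z_1|,|Z_2|\le R\}\,d\mathfrak m\,d\mathfrak m\le\ell^{2q-d}\int\psi\,d\mathfrak n.$$

*Proof.* For each fixed $s$, $F_s$ has the law of the time-$s$ map of the reverse flow $dZ=-aZ^{-1}ds+dB$. We work with this flow. Put
$$\zeta_j=u_j+iv_j=1/\bar Z_j,\qquad N=|\zeta_1|^2+|\zeta_2|^2,\qquad L_j=Y_j/r_j,$$
$$\Delta=|Z_1-\bar Z_2|,\qquad\omega=Y_1Y_2/\Delta^2.$$
Here $L_j$ starts at $1$, and $\omega$ is a decreasing function of the hyperbolic distance between $Z_1$ and $Z_2$. Itô's formula gives
$$\begin{aligned}
d\log|Z_j|&=-(a+\tfrac12)(u_j^2-v_j^2)\,ds+u_j\,dB,\\
d\log Y_j&=a(u_j^2+v_j^2)\,ds,\qquad d\log L_j=2av_j^2\,ds,\\
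d\log\Delta&=a(u_1u_2+v_1v_2)\,ds,\qquad d\log\omega=a|\zeta_1-\zeta_2|^2ds.
\end{aligned} \tag{9}$$

**Step 1: reduction.** Fix $\eta>0$ with $b-\eta+p>1$ and $b-\eta+\xi>1$. We will choose $\beta>1$ close to $1$. Put $k=\beta-2\xi\in(0,1)$ and
$$\Psi=\omega^{-\eta}(Y_1Y_2)^b\,|Z_1Z_2|^\xi\,(|Z_1|^k+|Z_2|^k)\,\Delta^{2-2b-\beta}.$$
This function is homogeneous of degree $2$.

It is $\mathfrak m\otimes\mathfrak m$-integrable on $\{1\le|w_1|+|w_2|\le2\}$. Indeed, the conditions for integrability at $y_j=0$, at $w_j=0$ and at $\Delta=0$ are respectively $b-\eta+p>1$, $b-\eta+\xi>1$ and $\beta<1+2p$.

We claim that for all $K>0$,
$$\mathbb E\int_0^\infty(r_1r_2/\mathsf D^2)^q\,1\{|Z_1|,|Z_2|\le K\mathsf D\}\,ds\lesssim K^d\,\Psi(w_1,w_2). \tag{10}$$
This implies the proposition. The radial part of $\mathfrak m\otimes\mathfrak m$ is $\lambda^{-3}d\lambda$, and Brownian scaling contributes a factor $\lambda^2$. Integrating $1\{\ell\le\lambda\mathsf D\le2\ell\}$ against $d\lambda/\lambda$ leaves (10) with $K=R/\ell$.

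Since $\mathsf D\le4\max_j|Z_j|$, we may assume $K\ge1/4$ in (10).

**Step 2: one point.** We show that for $1<\beta<\min(2,4a)$,
$$\mathbb E\int_0^\infty1\{|Z|\le Kr\}\,ds\lesssim K^dy^{2-\beta}|w|^\beta. \tag{11}$$
In this step $S=Y/|Z|$, and we may assume $K\ge1$.

By (9), $M=L^{-d}Y|Z|$ is a positive local martingale, and $2aS^3ds=ML^d\,d\log L$. Optional stopping at the hitting times of levels of $L$ gives
$$\mathbb E\int L^{\beta-2}S^3\,1_{L\le K}\,ds\lesssim K^{d+\beta-2}y|w|.$$
The drift of $Y^{2-\beta}|Z|^\beta$ is
$$S^{2-\beta}\big[\tfrac12(\beta-1)(\beta-4a)(1-S^2)+(2a+\tfrac\beta2)S^2\big]\le-cS^{2-\beta}+CS^3.$$
Multiply this process by the decreasing factor $L^{\beta-2}$ and stop when $L=K$. We get
$$\mathbb E\int(S/L)^{2-\beta}1_{L\le K}\,ds\lesssim K^{d+\beta-2}y^{2-\beta}|w|^\beta.$$
Since $|Z|\le Kr$ means $S/L\ge1/K$, (11) follows.

**Step 3: the main drift.** Let $\mathcal V_0=(L_1L_2)^{-q}\Psi(Z_1,Z_2)$, and write its drift as $\Gamma\mathcal V_0$. At $\beta=1$, (9) gives
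$$\begin{aligned}\Gamma={}&-ak(u_1-u_2)(\pi_1u_1-\pi_2u_2)+k(a+\tfrac12)(\pi_1v_1^2+\pi_2v_2^2)\\&+a(1-2b)v_1v_2-a\eta|\zeta_1-\zeta_2|^2,\end{aligned}$$
where $\pi_j=|Z_j|^k/(|Z_1|^k+|Z_2|^k)$.

The function $\Gamma$ is homogeneous of degree $2$ in $(\zeta_1,\zeta_2)$. On the compact set $\Sigma=\{N=1,\ v_1,v_2\ge0\}$ it is continuous, jointly with $\beta$. Let
$$\Sigma_0=\Sigma\cap\big(\{v_1=v_2=0\}\cup\{\zeta_1\zeta_2=0\}\big).$$

At $\beta=1$ we have $\Gamma\le-a\eta|\zeta_1-\zeta_2|^2$ on $\Sigma_0$. If $\zeta_j=0$, this holds because $\pi_j=1$. If $v_1=v_2=0$, it holds because $u\mapsto u|u|^{-k}$ is increasing.

So $\Gamma<0$ on $\Sigma_0$, except at the two points where $\zeta_1=\zeta_2\in\mathbb R$. At those points, for general $\beta$,
$$\Gamma=\tfrac12(\beta-1)(\beta-4a)u_1^2.$$
Thus $\partial_\beta\Gamma<0$ near them when $\beta$ is near $1$. We can therefore fix $\beta>1$, a neighbourhood $O$ of $\Sigma_0$, and positive constants such that $\Gamma\le-c_1$ on $O$ and $\Gamma\le C_1$ on $\Sigma$.

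On $\Sigma$ we have $v_1v_2\le2\omega$. By compactness there is $c_2>0$ such that, on $\Sigma\setminus O$ and for small $\omega$,
$$v_1,|u_2|\ge c_2\qquad\text{or}\qquad v_2,|u_1|\ge c_2. \tag{12}$$
In the first case both $Y_1/\Delta$ and $|X_2|/\Delta$ are at least $c_2^2/2$. The second case is symmetric.

**Step 4: a bounded correction.** The angle $\vartheta=\arg(Z_1-\bar Z_2)\in(0,\pi)$ satisfies
$$d\vartheta=a(u_1v_2-u_2v_1)\,ds.$$
Given $\delta>0$, choose a smooth odd nondecreasing function $h$ with $h=1$ on $[c_2^2/2,\infty)$, $h=0$ on some interval $[0,c_3]$, and $|xh'|+|x^2h''|\le\delta$. Such an $h$ is obtained by varying slowly in $\log x$. Put
$$\Upsilon_1=\vartheta\,h(X_2/\Delta)\,h(Y_1/\Delta),$$
and define $\Upsilon_2$ by exchanging the indices.

Suppose $\omega\le\delta c_3^2$. On the support of $\Upsilon_1$ we then have $Y_2\le\delta|X_2|$. Hence
$$d\Upsilon_1=\big[-a|u_2|v_1\,|h(X_2/\Delta)|\,h(Y_1/\Delta)+O(\delta N)\big]ds+O(\delta\sqrt N)\,dB,$$
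with constants independent of $\delta$.

Choose $C_2$ with $C_2ac_2^2\ge C_1+c_1$, and put $\mathcal V=\mathcal V_0e^{C_2(\Upsilon_1+\Upsilon_2)}\asymp\mathcal V_0$. The diffusion coefficient of $\log\mathcal V_0$ is $O(\sqrt N)$. Take $\delta$ small, and then $\omega_0<1/8$ small. By (12), the drift of $\mathcal V$ is at most $-c_1N\mathcal V/2$ while $\omega\le\omega_0$. With $\tau=\inf\{s:\omega\ge\omega_0\}$, we obtain
$$\mathbb E[\mathcal V_\tau;\tau<\infty]+\mathbb E\int_0^\tau N\mathcal V\,ds\lesssim\Psi(w_1,w_2). \tag{13}$$

**Step 5: proof of (10).** Before $\tau$ we have $\mathsf D\asymp\Delta$. Since $b<q$ and $Y_j\le\Delta$,
$$N\mathcal V\gtrsim(r_1r_2/\Delta^2)^q\,(\Delta/\max_j|Z_j|)^{2-\beta}.$$
By (13), the times before $\tau$ contribute $O(K^{2-\beta}\Psi)=O(K^d\Psi)$ to (10).

At time $\tau$ the two points are at bounded hyperbolic distance, and at a fixed positive distance if $\tau>0$. Let $\tilde r$ be the quantity $r$ for the flow restarted from $Z_1(\tau)$. After $\tau$, distortion gives $r_j\asymp\tilde r/L_j(\tau)$ and $\mathsf D\asymp\tilde r$. By the strong Markov property and (11), these times contribute at most
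$$CK^d\,\mathbb E\big[\big((L_1L_2)^{-q}Y_1^{2-\beta}|Z_1|^\beta\big)(\tau);\tau<\infty\big]\lesssim K^d\,\mathbb E[\mathcal V_\tau;\tau<\infty].$$
Now (13) proves (10). ∎

**Choice of parameters.** If $\kappa<\kappa_c$, fix admissible pairs $(q,p)$ and $(q',p)$ with $d-1<q<d/2<q'$. If $\kappa\ge\kappa_c$, fix an admissible pair $(q,p)$ with $q>d-6/\kappa\ge d/2$, taking $q$ as close to $d-6/\kappa$ as we wish. In both cases fix $\alpha\in(d-q,1)$. Define
$$\mathcal L_s^\varepsilon=\varepsilon^d\int\phi(r_s/\varepsilon)\,1\{|F_s|\le R\}\,d\mathfrak m.$$

**Corollary 10.**

(a) $\mathbb E\int_0^\infty(\mathcal L_s^\varepsilon)^2ds$ is $O(\varepsilon^d)$ if $\kappa<\kappa_c$, and $O(\varepsilon^{2(d-q)})$ otherwise.

(b) Let $\kappa<\kappa_c$. Expand the square in (a) and insert the factor $\psi\,1\{\ell\le\mathsf D\le2\ell\}$. The result is at most $\varepsilon^d\min(\ell/\varepsilon,\varepsilon/\ell)^c\int\psi\,d\mathfrak n$, for some $c>0$ and some finite measure $\mathfrak n$.

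(c) For each fixed $t>0$, almost surely $\int r_t^q\,1\{|F_t|\le R\}\,d\mathfrak m<\infty$.

*Proof.* We have $\phi(x)\le x^q$ and $\phi(x)\le x^{q'}$. For (b), apply Proposition 9 with $q$ when $\ell\ge\varepsilon$ and with $q'$ when $\ell<\varepsilon$. For (a), sum over dyadic $\ell\le4R$, using only $q$ when $\kappa\ge\kappa_c$.

For (c), Proposition 9 shows that for almost every $t$, almost surely, $\iint(r_1r_2)^q1\{\mathsf D\ge1,\ |Z_1|,|Z_2|\le R'\}\,d\mathfrak m\,d\mathfrak m$ is finite for all integers $R'$. Restrict $w_2$ to a disc on which $|F_t|\ge R+1$. This gives (c) for almost every $t$, and scaling gives it for every $t>0$. ∎

## 6. Martingale approximation and proof of Theorem 2

Let $\chi_w\ge0$ be a fixed continuous function of the hyperbolic distance to $w$, compactly supported in $Q(w)$ and normalized by $\int\chi_w(\cdot)\,y^{-2}dA(w)=1$. Put
$$k_F^\varepsilon(f;w)=\mathcal H_F^\varepsilon(f\cdot\chi_w\circ g),\qquad H_s^\varepsilon(f)=\mathcal H^\varepsilon_{F_s}(f)=\int k^\varepsilon_{F_s}(f;w)\,y^{-2}dA(w).$$
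By the Schwarz–Pick lemma, $F_s(Q(w))\subset Q(F_s(w))$. So for $R$ depending only on the support of $f$, Proposition 8 gives
$$|H_s^\varepsilon(f)|\lesssim\|f\|_\infty\,\mathcal L_s^\varepsilon. \tag{14}$$

Fix $0<\eta<\min(q,1)$ with $p+\eta\le4a-1$. For a sufficiently large $R'$, put
$$I_t=\int r_t^q\,S^p|w|^{-\eta}y^{-2}\,1\{|F_t|\le R'\}\,dA.$$
For $t>0$, this is almost surely finite by Corollary 10(c). The deterministic quantity $I_0$ is finite because $p+q>1$ and $\eta<q$. Below, $\mathcal C_t$ denotes a finite $\mathcal F_t$-measurable variable that does not depend on $\varepsilon\le1$, with $\mathcal C_0$ deterministic.

**Lemma 11.** Fix $t\ge0$, $R$ and $C_0$. Given $\mathcal F_t$, the expected area of
$$\{z\in\gamma[t,\infty)^\varepsilon:\ |z|\le R,\ \operatorname{dist}(z,D_t^c)\le C_0\varepsilon\}$$
is at most $\mathcal C_t\,\varepsilon^{2-q}$.

*Proof.* Among the points of $F_t(\tilde\gamma)$ that have modulus at most $R+1$ and lie within $(C_0+1)\varepsilon$ of $D_t^c$, choose a maximal $\varepsilon$-separated family $F_t(w_i)$, with $w_i\in\tilde\gamma$. The area in question is at most $C\varepsilon^2$ times the size of this family.

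Follow the vertical ray from $w_i$ until its image leaves $B(F_t(w_i),\varepsilon)$. Along this segment $\int r_t\,dy/y\ge\varepsilon$, and $y\le\mathcal C_t$. So the segment contains a point $w_i'$ at which $r_t^qy^{-\eta}\ge\varepsilon^q/\mathcal C_t$.

Also $r_t(w_i')\lesssim\varepsilon$. Hence $F_t(Q(w_i'))\subset B(F_t(w_i),C\varepsilon)$, and the discs $Q(w_i')$ have bounded overlap. On these discs $\operatorname{dist}(w,\tilde\gamma)\le Cy$. Therefore the size of the family is at most
$$\mathcal C_t\,\varepsilon^{-q}\int r_t^q\,y^{-\eta-2}\,1\{\operatorname{dist}(w,\tilde\gamma)\le Cy,\ |F_t|\le R'\}\,dA.$$
By (B) with exponent $p+\eta$, the conditional mean of the integral is $O(I_t)$. ∎

**Proposition 12.** Let $f\in C_c(\mathbb C)$ and $0\le s<t\le\infty$. Then
$$X^\varepsilon_{s,t}(f)=\int_s^tH_u^\varepsilon(f)\,dW_u+O_{\mathbb P}(\varepsilon^{d-q}). \tag{15}$$
If $(s,t)=(0,\infty)$ and $f\in C_c(\mathbb H)$, the remainder is deterministic for small $\varepsilon$. Moreover, $\mu_{s,t}(f)\in L^2$, $A^\varepsilon_{s,t}(f)\to\mu_{s,t}(f)$ in $L^1$, and $\mathbb E[\mu_{s,\infty}(f)\mid\mathcal F_s]=\int fG_{F_s}\,dA$.

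*Proof.* For $t<\infty$ we have
$$\Big|\mathbb E[A^\varepsilon_{0,\infty}(f)-A^\varepsilon_{0,t}(f)\mid\mathcal F_t]-\int fG_{F_t}\,dA\Big|\le\mathcal C_t\,\varepsilon^{d-q}. \tag{16}$$
Indeed, where $\delta_z>C_0\varepsilon$, (5) bounds the pointwise error by $CG_{F_t}(\varepsilon/\delta_z)^{d-q}$. Elsewhere the same expression bounds $G_{F_t}$, and Lemma 11 bounds the area term. The integral of this expression over the support of $f$ is $O(\varepsilon^{d-q}I_t)$.

Apply Lemma 7(b). Use Lemma 11 at $t=0$ to discard the region $\operatorname{Im}z\le\varepsilon$, and use (16) at $t=0$ for the mean. This gives
$$A^\varepsilon_{0,\infty}(f)=\int fG\,dA+\int_0^\infty\varepsilon^{d-2}J^\varepsilon_{F_u}(f)\,dW_u+O_{L^1}(\varepsilon^{d-q}).$$
For $f\in C_c(\mathbb H)$ and small $\varepsilon$, nothing is discarded, so the remainder is deterministic.

By (14) and Corollary 10(a), the integrands converge in $L^2(du\otimes\mathbb P)$ to $\int f\dot G_{F_u}\,dA$. So $A^\varepsilon_{0,\infty}(f)$ converges in $L^1$ to a square-integrable limit, which must be $\mu_{0,\infty}(f)$. Subtracting proves (15) for $(0,\infty)$, with the remainder bounded in $L^1$. The last three assertions follow from $|A^\varepsilon_{s,t}(f)|\le A^\varepsilon_{0,\infty}(|f|)$ and (16).

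Conditioning on $\mathcal F_t$ and using (16) proves (15) for $(0,t)$. Finally, $X^\varepsilon_{0,s}+X^\varepsilon_{s,t}-X^\varepsilon_{0,t}$ is $\varepsilon^{d-2}$ times area measure on $\gamma[0,s]^\varepsilon\cap\gamma[s,t]^\varepsilon$. Lemma 11 at time $s$ bounds this term. ∎

**Proof of Theorem 2.** Part (a) follows from Proposition 12, (14) and Corollary 10(a), because $d-q$ can be taken arbitrarily close to $6/\kappa$.

For (b), every double point belongs to $K=\gamma[0,s]\cap\gamma[s,t]$ for some rationals $0<s<t$. By (C), one of these sets has Hausdorff dimension greater than $d-6/\kappa-\eta/2$. Lower Minkowski dimension is at least Hausdorff dimension. So for all small $\varepsilon$,
$$X^\varepsilon_{0,s}(1)+X^\varepsilon_{s,t}(1)-X^\varepsilon_{0,t}(1)\ge\varepsilon^{d-2}\operatorname{Area}(K^\varepsilon)\ge3\varepsilon^{6/\kappa+\eta}.\qquad∎$$

## 7. The central limit theorem

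From now on $\kappa<\kappa_c$. Let $\mathcal S$ be the compact class of univalent functions on $\mathbb D$ with value $0$ and derivative $1$ at the origin. Write $[\Phi]=(\Phi-\Phi(0))/\Phi'(0)$. The *shape* of $F$ at $w$ is
$$\mathbf s(F,w)=(\arg w,[F\circ m_w])\in(0,\pi)\times\mathcal S.$$

Under $\mathbb P^*$, the shape $\mathbf s_u=(\theta_u,[\Phi\circ\varphi_u])$ converges in law to a probability measure $\pi_\infty$ that does not depend on the initial state.

To see this, write $\varphi_u=\varphi_{u-L}\circ\varphi$. By (3), $\varphi$ is a function of $\theta|_{[u-L,u]}$, and it is $O(e^{-L})$ on compact sets. By distortion, $[\Phi\circ\varphi_u]-[\varphi]=O(e^{-L})$ on compact sets. For fixed $L$, the law of $\theta|_{[u-L,u]}$ converges in total variation to the stationary law. Let $u\to\infty$ and then $L\to\infty$.

**Lemma 13.** Let $\Xi$ be a bounded, compactly supported Borel function on $(0,\pi)\times\mathcal S\times(0,\infty)$ that is continuous $\pi_\infty\otimes dx$-almost everywhere. For $f\in C_c(\mathbb C)$ and $t\le\infty$,
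$$T_t^\varepsilon:=\varepsilon^d\int_0^t\!ds\int f(F_s(w))\,\Xi\big(\mathbf s(F_s,w),r_s(w)/\varepsilon\big)\frac{dA(w)}{|w|^4}\ \to\ m(\Xi)\,\mu_{0,t}(f)$$
in $L^1$. Here
$$m(\Xi)=c_\kappa\iint\Xi\,\sin^{1-4a}\theta\ x^{-d-1}\,d\pi_\infty\,dx,\qquad c_\kappa>0.$$

*Proof.* Change variables to $z=F_s(w)$ and to radial time, using (2). Each $z$ then contributes
$$\frac{\varepsilon^{d-2}}{2a}f(z)\int\Xi(\mathbf s_u,x_u)\,x_u^{-2}\,du,\qquad x_u=x_0e^{-u}.$$
Start radial time at capacity time $t$, so that $x_0=r_t(F_t^{-1}(z))/\varepsilon$. Passing to $\mathbb P^*$ gives
$$\mathbb E[T^\varepsilon_\infty-T^\varepsilon_t\mid\mathcal F_t]=c_\kappa\int fG_{F_t}\int_0^{x_0}\mathbb E^*\big[\Xi(\mathbf s_u,x)\sin^{1-4a}\theta_u\big]\frac{dx}{x^{d+1}}\,dA,$$
where $u=\log(x_0/x)$. The inner integral is bounded. By dominated convergence, the right side tends in $L^1$ to $m(\Xi)\,\mathbb E[\mu_{t,\infty}(f)\mid\mathcal F_t]$.

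Suppose $\Xi$ is supported in $\{x\le M\}$, and let $t<t'$. The same formula with absolute values shows that points within $5M\varepsilon$ of $D_t^c$ contribute $o(1)$ in $L^1$ to $T^\varepsilon_{t'}-T^\varepsilon_t$. Any other point contributes $O(\varepsilon^{d-2}|f(z)|)$, and only if it lies in $\gamma[t,t']^{2M\varepsilon}$. By Proposition 12,
$$|T^\varepsilon_{t'}-T^\varepsilon_t|\le C\mu_{t,t'}(|f|)+o_{L^1}(1).$$

Now take a finite partition $(t_k)$ of $[0,t]$. Up to $o_{L^1}(1)$, the increments of $T^\varepsilon_\cdot-m(\Xi)\mu_{0,\cdot}(f)$ equal adapted variables that are bounded by $C\mu_{t_k,t_{k+1}}(|f|)$ and have conditional means $o_{L^1}(1)$. Orthogonality of martingale differences gives
$$\limsup_{\varepsilon\to0}\mathbb E|T_t^\varepsilon-m(\Xi)\mu_{0,t}(f)|\lesssim\Big(\mathbb E\sum_k\mu_{t_k,t_{k+1}}(|f|)^2\Big)^{1/2}.$$
The right side tends to $0$ as the partition is refined, since $\Theta$ is continuous and $\mu_{0,\infty}(|f|)\in L^2$. ∎

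**Proposition 14.** There is $\sigma\in[0,\infty)$ such that, for $f_1,f_2\in C_c(\mathbb C)$ and $t\le\infty$,
$$\varepsilon^{-d}\int_0^tH_s^\varepsilon(f_1)H_s^\varepsilon(f_2)\,ds\to\sigma^2\mu_{0,t}(f_1f_2)\quad\text{in }L^1.$$

*Proof.* Write the product as a double integral of $k^\varepsilon_{F_s}(f_1;w_1)\,k^\varepsilon_{F_s}(f_2;w_2)$. Insert continuous cutoffs $\psi(w_1,w_2)$ and $\psi_0(r_s(w_1)/\varepsilon)$ with values in $[0,1]$. Here $\psi$ is dilation invariant with compact support in $\mathbb H^2$ modulo dilations, and $\psi_0\in C_c(0,\infty)$.

On the support of $\psi$ we have $\mathsf D\asymp r_s(w_1)$. By Proposition 8 and Corollary 10(b), choosing first $\psi$ and then $\psi_0$ makes the $L^1$ error arbitrarily small, uniformly in $\varepsilon$.

With the cutoffs in place, each $f_j$ is evaluated only within $O(\varepsilon)$ of $F_s(w_1)$. Replacing it by the constant $f_j(F_s(w_1))$ costs $o_{L^1}(1)$, by uniform continuity and Corollary 10(a). What remains is $T_t^\varepsilon$ with $f=f_1f_2$ and
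$$\Xi=\varepsilon^{-2d}\,\frac{|w_1|^4}{y_1^2}\,\psi_0\Big(\frac{r_F(w_1)}\varepsilon\Big)\,k_F^\varepsilon(1;w_1)\int\psi(w_1,w_2)\,k_F^\varepsilon(1;w_2)\frac{dA(w_2)}{y_2^2}.$$

This expression is invariant under dilations of $\mathbb H$, and under similarities of the image with $\varepsilon$ rescaled. So it depends only on $\mathbf s(F,w_1)$ and $x=r_F(w_1)/\varepsilon$. It is compactly supported, and it is bounded by Proposition 8. By Lemma 7(c), for each shape it is jointly continuous at all but countably many $x$.

Hence Lemma 13 applies. As the cutoffs increase to $1$, the uniform error bound shows that $m(\Xi)$ converges. Its limit is $\sigma^2$. ∎

**Proof of Theorem 1, except that $\sigma>0$.** Since $q<d/2$, the remainder in (15) is negligible. The second-moment statement follows from Propositions 12 and 14.

Let $M^\varepsilon$ be a linear combination of the martingales $\varepsilon^{-d/2}\int1_{[s_j,t_j]}H^\varepsilon(f_j)\,dW$. By Proposition 14, $\langle M^\varepsilon\rangle_\infty$ converges in probability to the conditional variance $\mathsf V$, given $\gamma$, of the claimed limit.

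By (14) and Corollary 10(c), $\varepsilon^{-d/2}H_s^\varepsilon(f_j)\to0$ for $ds\otimes\mathbb P$-almost every point. These functions are bounded in $L^2$, so they tend to $0$ in $L^1$ on bounded time intervals.

Stop $M^\varepsilon$ when its bracket reaches a constant $K$. Let $N=\int h\,dW$, with $h$ a compactly supported deterministic step function. Then $\langle M^\varepsilon,N\rangle_\infty\to0$ boundedly in probability. For the terminal values of the stochastic exponentials,
$$\mathbb E[\mathcal E(iM^\varepsilon)\mathcal E(iN)]=\mathbb E\big[\mathcal E(iM^\varepsilon+iN)\,e^{-\langle M^\varepsilon,N\rangle_\infty}\big]\to1.$$
The variables $\mathcal E(iN)$ have mean $1$ and span a dense subspace of $L^2$. So the bounded variables $\mathcal E(iM^\varepsilon)$ converge weakly to $1$.

Letting $K\to\infty$, we obtain $\mathbb E[Ye^{iM^\varepsilon_\infty}]\to\mathbb E[Ye^{-\mathsf V/2}]$ for the unstopped martingale and every bounded $\mathcal F_\infty$-measurable $Y$. This is the asserted joint convergence. ∎

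## 8. The variance is positive

Within distance $\varepsilon/2$ of the tip, the curve's neighbourhood already covers everything, while the natural length still fluctuates. The next lemma makes this quantitative.

Let $U=\mathbb D\cap\mathbb H$. Fix a small $\delta_0>0$, and let $\tau_\delta=\inf\{u:\sqrt u+|W_u|=\delta\}$.

**Lemma 15.** Given $c_0,C_1>0$, there is $c>0$ with the following property. Let $F$ be conformal on $\mathbb H$, with $\operatorname{diam}F(U)\le1/2$ and $|F'(i)|\ge c_0$. Put $h_u=\int_U|F'|^d\,\dot G_{F_u}\,dA$. Then
$$\mathbb E\int_0^{\tau_{\delta_0}}(|h_u|-C_1)_+\,du\ge c.$$

*Proof.* These maps $F$ form a compact family modulo translations. For a conformal map $\psi$ of $\mathbb H$ into $\mathbb H$, put $\Omega_\psi=1_U(\psi)\,|(F\circ\psi)'|^d$. Then $h_u=\int\Omega_{F_u}\dot G\,dA$, and
$$\int\Omega_\psi^{2/d}\,dA\le\operatorname{Area}F(U)\le1. \tag{17}$$
For the maps $\psi$ used below, $|\psi(w)-w|$ is uniformly bounded. So the functions $\Omega_\psi$ have a common bounded support.

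**Step 1: a corner makes the integral large.** Let $\varsigma(w)=\sqrt{w^2-1}$ be the vertical slit map. For a small fixed $\lambda$, put
$$\psi_x(w)=\lambda\,\varsigma\big(\tfrac12+\varsigma(1+(w+x)/\lambda)\big).$$
This is $F_{t_0}$, with $t_0=\lambda^2/a$, for the step driving function equal to $0$ and then $\lambda/2$ on the two halves of $[0,t_0)$, with terminal value $3\lambda/2+x$. We take $\lambda$ and $x$ so small that $\sqrt{t_0}+3\lambda/2+x<\delta_0/4$.

We have $\psi_0(0)=i\lambda\sqrt3/2\in U$. As $w\to0$, uniformly in $F$,
$$\Omega_{\psi_0}(w)=(c_F+o(1))|w|^{-d/2},\qquad c_F\asymp1.$$
By scaling, (17) and $|\dot G|\lesssim|w|^{d-3}$, as $x\downarrow0$,
$$x^{1-d/2}\int\Omega_{\psi_x}\dot G\,dA\to c_F\int|w+1|^{-d/2}\dot G(w)\,dA(w).$$
The last integral converges because $1<d<2$. It is strictly negative, because $\dot G$ is odd in $\operatorname{Re}w$ and positive for $\operatorname{Re}w>0$. So we can fix $x$ such that $|\int\Omega_{\psi_x}\dot G\,dA|\ge C_1+3$ for all $F$.

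**Step 2: smoothing.** Put
$$K_\delta(w)=\frac1{\mathbb E\tau_\delta}\,\mathbb E\int_0^{\tau_\delta}\dot G_{F_u}(w)\,du.$$
For $|w|\ge C\delta$ we have $K_\delta=\dot G+O(\delta G/|w|^2)$.

For the remaining $w$, consider $Z_u=g_u(w)-W_u$ under $\mathbb P^*$, where $W$ has drift $(4a-1)\operatorname{Re}(1/Z)$. With $S=S(Z)$, the drifts of $|Z|^{1/2}$ and $(\operatorname{Im}Z)^{1/2}$ are
$$\tfrac12|Z|^{-3/2}\big[(\tfrac34-3a)(1-S^2)+(\tfrac12-a)S^2\big]\quad\text{and}\quad-\tfrac a2|Z|^{-3/2}S^{1/2}.$$
Since $a>1/4$, a positive combination of the two has drift at most $-|Z|^{-3/2}$. Hence $\mathbb E^*\int|Z|^{-3/2}du\lesssim|w|^{1/2}$, the integral being taken up to the lifetime of $Z$.

We have $|\dot G_{F_u}|\lesssim G_{F_u}/|Z_u|$, $\tau_\delta\le\delta^2$ and $\mathbb E\tau_\delta\asymp\delta^2$. So Hölder's inequality gives
$$|K_\delta(w)|\lesssim G(w)\,\delta^{-4/3}|w|^{1/3}.$$
Consequently $K_\delta\in L^{2/(2-d)}$ on bounded sets, and $|K_\delta|\lesssim|w|^{d-3}$ uniformly in $\delta$. Since $\Omega_{\psi_x}$ is bounded near $0$, we can fix $\delta<\delta_0/2$ such that $|\int\Omega_{\psi_x}K_\delta\,dA|\ge C_1+2$ for all $F$.

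**Step 3: the support theorem.** If $\psi\to\psi_x$ locally uniformly and the maps $F$ converge, then $\Omega_\psi$ converges almost everywhere. By (17), it converges weakly in $L^{2/d}$. By compactness, $|\int\Omega_\psi K_\delta\,dA|\ge C_1+1$ for all $F$ and all $\psi$ near $\psi_x$.

Approximate the step driving function in $L^1$ by continuous functions with the same terminal value. By the support theorem for Brownian motion, with positive probability $F_{t_0}$ is near $\psi_x$ and $\sqrt{t_0}+\sup_{[0,t_0]}|W|<\delta_0/2$. On this event, $t_0+\tilde\tau_\delta\le\tau_{\delta_0}$, and the Markov property gives
$$\Big|\mathbb E\Big[\int_{t_0}^{t_0+\tilde\tau_\delta}h_u\,du\ \Big|\ \mathcal F_{t_0}\Big]\Big|\ge(C_1+1)\,\mathbb E\tau_\delta.$$
This proves the lemma. ∎

**Proof that $\sigma>0$.** Take $f\in C_c(\mathbb C)$ with $f=1$ on $B(0,10)$, and write $H_s=H_s^\varepsilon(f)$. Consider the measure
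$$\mathsf M=\varepsilon^d\,\mathbb P\otimes ds\otimes y^{-3}dy.$$
Call $(s,y)$ *good* if

1. $F_s(yU)\subset B(0,10)$, $\operatorname{diam}F_s(yU)\le\varepsilon/2$ and $r_s(iy)\ge c_0\varepsilon$;
2. $y\,\mathcal L_s^\varepsilon\le C_0\varepsilon^d$.

We first show that, for suitable $c_0$ and $C_0$, the good set has $\mathsf M$-measure bounded below as $\varepsilon\to0$. By Lemma 13 and distortion, this is true of the set $\{r_s(iy)\asymp\varepsilon,\ |F_s(iy)|\le2\}$. For $\delta>0$ we have
$$F_{s+y^2}(\delta y\,\cdot)=F_s\big(y\tilde F_1(\delta\,\cdot)\big),$$
where $\tilde F_1$ is independent of $\mathcal F_s$, is continuous at $0$, and satisfies $\tilde F_1(0)\in\mathbb H$ with positive probability.

By distortion, we can fix $\delta$ and $c_0$ so that, for $(s,y)$ in the set above, condition 1 holds at $(s+y^2,\delta y)$ with conditional probability bounded below. The map $(s,y)\mapsto(s+y^2,\delta y)$ multiplies $ds\,y^{-3}dy$ by a constant. So condition 1 holds on a set of measure bounded below.

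Condition 2 fails on a set of measure
$$\frac{\varepsilon^{-d}}{2C_0^2}\,\mathbb E\int_0^\infty(\mathcal L_s^\varepsilon)^2ds\lesssim C_0^{-2}.$$
Taking $C_0$ large proves the claim.

Now let $(s,y)$ be good, and put $F=F_s(y\,\cdot)/\varepsilon$. For $u\le\tilde\tau_{\delta_0}$, split $y\varepsilon^{-d}H_{s+y^2u}$ according to whether $z\in F_s(yU)$.

On $F_s(yU)$ we have $f=1$ and $\delta_z\le\varepsilon/2$. So $J^\varepsilon$ vanishes there, and this part equals $-h_u$, with $h_u$ as in Lemma 15.

By Proposition 8, the other part is bounded by the portion of $y\varepsilon^{-d}\mathcal L^\varepsilon_{s+y^2u}$ that comes from $|w|\ge y/10$. For small $\delta_0$, the map $\tilde F_u$ extends by reflection to $\{|w|\ge1/10\}$ and is $C^1$-close to the identity there. A change of variables therefore bounds this part by $Cy\varepsilon^{-d}\mathcal L_s^\varepsilon\le CC_0$.

Lemma 15, with $C_1=CC_0+1$, now shows that at every good $(s,y)$,
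$$y^{-2}\,\mathbb E\Big[\int_s^{s+y^2}(y\varepsilon^{-d}|H_u|-1)_+\,du\ \Big|\ \mathcal F_s\Big]\ge c.$$
Integrate against $\mathsf M$ and use Fubini's theorem. For all small $\varepsilon$,
$$0<c'\le\varepsilon^d\,\mathbb E\int_0^\infty\!du\int_0^\infty(y\varepsilon^{-d}|H_u|-1)_+\,\frac{dy}{y^3}=\tfrac12\,\varepsilon^{-d}\,\mathbb E\int_0^\infty H_u^2\,du.$$
By Proposition 14, $\sigma>0$. This completes the proof of Theorem 1. ∎
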